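\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\fM}{\mathfrak M}
\newcommand{\II}{\mathbb I}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sR}{\mathsf R}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\blacksquare$\medskip}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\fac}{fac}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Crit}{Crit}

\title{Shifted Yangians and curve-counting moduli spaces\\ of toric Calabi-Yau 3-folds}
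\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the affine Yangian of $\mathfrak{gl}(1)$, shifted by $-1$ and by $+1$ respectively, acts on the localized critical cohomology of the Donaldson-Thomas and Pandharipande-Thomas moduli spaces of every smooth toric Calabi-Yau 3-fold, in every curve class. We decompose these representations into simple modules and prove that their Cartan parts determine them. This extends work of Rap\v{c}\'ak, Soibelman, Yang and Zhao on $\C^3$ and the resolved conifold. On the way we prove the conjecture of Pandharipande and Thomas that the Calabi-Yau torus has nonsingular fixed loci in moduli spaces of stable pairs.

We also prove the conjecture of Rap\v{c}\'ak, Soibelman, Yang and Zhao for perverse coherent systems framed by copies of the structure sheaf on the toric resolutions of $xy=z^mw^n$, for every generic stability condition. The resulting highest weight modules are simple.
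\end{abstract}

\tableofcontents

\section{Introduction}

The cohomological Hall algebra (COHA) of Kontsevich and Soibelman \cite{KS} acts by raising operators on the vanishing cycle cohomology of moduli spaces of framed sheaves on a Calabi-Yau 3-fold. Rap\v{c}\'ak, Soibelman, Yang and Zhao \cite{RSYZ} predicted that in the toric case these operators form one half of a shifted Yangian, and that the other half acts as well. Their main theorem \cite[Theorem 1.3.2]{RSYZ} concerns the affine Yangian $Y_l$ of $\mathfrak{gl}(1)$ with shift $l$, in two examples. The first is an action of $Y_{-1}$ for the Hilbert schemes of points of $\C^3$. The second is an action of $Y_1$ on the Pandharipande-Thomas side of the resolved conifold.

We extend this theorem in two directions. For the Donaldson-Thomas (DT) and Pandharipande-Thomas (PT) moduli spaces we treat all toric Calabi-Yau 3-folds and all curve classes. For the resolutions of $xy=z^mw^n$ we treat all chambers of stability conditions, with the whole Yangian of the quiver in place of $Y_{\pm1}$. In both cases we identify the modules.

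\subsection{DT and PT moduli spaces}

Let $X$ be a smooth quasi-projective toric Calabi-Yau 3-fold, covered by invariant charts $U_\alpha\cong\C^3$ centred at its fixed points $\alpha$. It may contain compact divisors. Let $T$ be the 2-dimensional torus that preserves the volume form, and let $K$ be the fraction field of $H_T^*(\mathrm{pt})$. For an equivariant vector bundle $E$ with equivariant Chern roots $\xi$ put $c(z;E)=\prod(z-\xi)$, and extend this multiplicatively to $K$-theory.

Fix $\beta\in H_2(X,\Z)$. Let $\fM^-_{n,\beta}=I_n(X,\beta)$ be the Hilbert scheme of curves and $\fM^+_{n,\beta}=P_n(X,\beta)$ the moduli space of stable pairs. Each has a universal complex $\II=[\cO\to\mathbb F]$, in degrees $0$ and $1$. Let $\varphi$ be the DT sheaf of vanishing cycles \cite{BBDJS}, formed with any $T$-equivariant orientation. We use only its description on equivariant critical charts \cite{Jo}. Put
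\[
V^\pm_\beta=\bigoplus_n H^*_T(\fM^\pm_{n,\beta},\varphi)\otimes_{H_T^*(\mathrm{pt})}K .
\]
As $\varphi$ is self-dual, this is the cohomology theory used in \cite{RSYZ}. Write $Y^\alpha_l$ for the Yangian whose parameters $\hbar_1,\hbar_2,\hbar_3$ are the weights of the coordinates on $U_\alpha$.

\begin{thm}\label{thm:A}
For every $X$ and $\beta$ the following hold.
\begin{enumerate}
\item The algebras $Y^\alpha_{\pm1}$ act on $V^\pm_\beta$ and commute with one another. The Cartan current of $Y^\alpha_{\pm1}$ acts by cup product with $c(z;\II|_\alpha)^{\pm1}$. The raising and lowering operators are convolutions with the Hecke correspondences at $\alpha$ between the $T$-fixed loci.
\item There is a decomposition into pairwise non-isomorphic simple modules
\[
V^\pm_\beta\cong\bigoplus_C\ \bigotimes_\alpha L^\pm_{\alpha,C},
\]
where $C$ runs over the $T$-fixed Cohen-Macaulay curves of class $\beta$. The module $L^-_{\alpha,C}$ is simple with highest weight $c(z;I_C|_\alpha)^{-1}$, and $L^+_{\alpha,C}$ is simple with lowest weight $c(z;I_C|_\alpha)$.
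\item Any action of $\bigotimes_\alpha Y^\alpha_{\pm1}$ on $V^\pm_\beta$ with the same Cartan currents is conjugate to this one by an invertible cohomology class on the fixed locus.
\end{enumerate}
\end{thm}

All restrictions to $\alpha$ are derived. The case $X=\C^3$, $\beta=0$ of part (1) is \cite[Theorem 1.3.2(1)]{RSYZ}.

The main difficulty occurs for stable pairs whose curve has three branches at a fixed point. The fixed loci then have positive dimension, the Cartan currents have Jordan blocks, and there is no basis of fixed points. Pandharipande and Thomas conjectured that the $T$-fixed loci are nonsingular \cite[Conjecture 2]{PT}. We need, and prove, a more precise statement.

\begin{thm}\label{thm:smooth}
Every connected component of the scheme $P_n(X,\beta)^T$ is an iterated $\PP^1$-bundle over a point. In particular it is nonsingular.
\end{thm}

\subsection{Perverse coherent systems}

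Now let $X=X_{m,n}$ be a toric crepant resolution of $xy=z^mw^n$. It is derived equivalent to the Jacobi algebra of a quiver with potential \cite{Na}. Let $P_0$ be the projective module that corresponds to $\cO_X$. A {\it perverse coherent system} of rank $\nu$ is a finite-dimensional module $F$ with a map $s:P_0^{\oplus\nu}\to F$.

Dimension vectors lie in the root lattice of affine type $A_{m+n-1}$, with imaginary root $\delta$. A stability condition is a real linear function $\zeta$ on this lattice. It is {\it generic} if it vanishes on no root. The system $(F,s)$ is {\it stable} if $\zeta<0$ on the nonzero submodules of $F$ and $\zeta>0$ on the nonzero quotients of $\coker s$. The moduli space $\fM_\zeta$ of stable systems is a critical locus. It carries an action of $\tilde T=T\times(\C^*)^\nu$, and in this setting $K$ denotes the fraction field of $H^*_{\tilde T}(\mathrm{pt})$.

The roots on which a generic $\zeta$ is negative have a basis of simple roots $\alpha_i^\zeta$. These are the classes of the simple objects $S_i$ of the heart that \cite[\S8.1]{RSYZ} attaches to $\zeta$. The quiver $Q_\zeta$ of this heart is recalled in \S\ref{sec:pcs}. It is one of the quivers associated with $\widehat{\mathfrak{gl}}(m|n)$.

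\begin{thm}\label{thm:B}
Let $\zeta$ be generic, on either side of the hyperplane $\zeta(\delta)=0$. Put $\mu_i=-\nu\,\chi(\cO_X,S_i)$. Then the shifted Yangian $Y_\mu(Q_\zeta)$ acts on $H^*_{\tilde T}(\fM_\zeta,\varphi)\otimes K$. Its Cartan currents act by tautological classes, and its $i$-th raising operators change the dimension vector by $\alpha^\zeta_i$. The module is simple, and the class of the system $F=0$ is a highest weight vector.
\end{thm}

By Riemann-Roch, $\mu_i=-\nu\,\mathrm{ch}_3(S_i)$. Thus Theorem \ref{thm:B} proves \cite[Conjecture 1.2.1]{RSYZ} for $X_{m,n}$ and the cycles $\nu[X]$, with the shift given by the intersection pairing proposed there.

\begin{rmk}
a) The conifold statement of \cite{RSYZ} is formulated for the individual chambers on the PT side, and is then applied to the PT space, which is their limit. In an individual chamber the shift is not $1$. The function $h(z)$ of \cite[\S6.4]{RSYZ} has degree $2d+1$ on a pyramid partition with $d$ unpaired black stones. For pyramids of length $2$ and $d=1$ it gives $[e_0,f_0]$ opposite nonzero eigenvalues on two states linked by $e_0$, whereas $[e_0,f_0]$ is central in $Y_1$. Theorem \ref{thm:A} gives the action of $Y_1$ for the PT space itself, and Theorem \ref{thm:B} covers the individual chambers.

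b) We do not treat the part of the conjecture of \cite{RSYZ} in which the cycle contains divisors; see \cite{BR} for those moduli spaces. As in \cite{RSYZ}, all our actions are on localized cohomology.
\end{rmk}

\subsection{Relation to earlier work}

Cao, Okounkov, Zhou and Zhou \cite{COZZ} construct shifted Yangian actions for all framed symmetric quivers with potential, with the cyclic stability condition. Irreducibility over their $R$-matrix Yangian is studied in \cite{COZZ,Cao}. Botta and Tamagni \cite{BT} construct actions on the cohomology of based quasimap spaces, which include the PT vertex with one leg, and so prove Costello's conjecture. These Yangian actions start from a presentation of the moduli space by a quiver with potential. Theorem \ref{thm:A} needs no such presentation.

The modules $L^-_{\alpha,C}$ are rational versions of the plane partition modules of \cite{FJMM}, and the DT fixed points are classical \cite{MNOP}. So the main new content of Theorem \ref{thm:A} is its PT half. Gaiotto and Rap\v{c}\'ak \cite[\S4.4]{GR} proposed that three-leg PT box configurations span Yangian modules; see also \cite{KN}. The link between these configurations and double dimers is due to Jenne, Webb and Young \cite{JWY}. Here double dimers appear as the discrete invariants of rank two lattices. We compute with the topological field theory of Khovanov \cite{Kh}, which Stroppel and Webster \cite{SW} related to convolution on iterated $\PP^1$-bundles in the setting of Springer fibres.

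Representations of quiver Yangians on crystals were proposed in \cite{LY}, and for the chambers of the conifold in \cite{GLY}. The moduli spaces $\fM_\zeta$ were described by mutations in \cite{NN} and \cite[\S3]{Na}, where the fixed points are shown to be isolated for the conifold and for the chambers between the noncommutative DT and the DT spaces. In those cases the existence of an action can also be approached through \cite{COZZ}. Our proof of Theorem \ref{thm:B} treats all chambers at once, and gives simplicity.

\subsection*{Contents of the paper}

In \S\ref{sec:yangian} we define the shifted Yangians and reduce the number of relations to be checked. In \S\ref{sec:fixed} we describe the fixed loci by lattices and prove Theorem \ref{thm:smooth}. The operators are constructed in \S\ref{sec:operators}, which ends with the proof of Theorem \ref{thm:A}. Theorem \ref{thm:B} is proved in \S\ref{sec:pcs}. The appendix compares critical cohomology with the cohomology of a smooth fixed locus.

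\section{The shifted Yangian of a symmetric quiver}\label{sec:yangian}

\subsection{Generators and relations}

Let $Q$ be a symmetric quiver with vertex set $I$, whose arrows $a$ have weights $\hbar_a\in K$. Put $s_{ij}=(-1)^{\delta_{ij}+\#\{a:i\to j\}}$ and
\[
\fac_{ij}(z)=z^{-\delta_{ij}}\prod_{a:i\to j}(z+\hbar_a),\qquad
\phi_{ij}(z)=s_{ij}\frac{\fac_{ij}(z)}{\fac_{ji}(-z)}=\frac{\prod_{a:i\to j}(z+\hbar_a)}{\prod_{a:j\to i}(z-\hbar_a)} .
\]
For a word $\mathbf e=e_{i_1}(g_1)\cdots e_{i_k}(g_k)$ with $g_a\in K[x]$, let $\Sh(\mathbf e)$ be the symmetrization of
\[
\prod_a g_a(x_a)\prod_{a<b}\fac_{i_ai_b}(x_a-x_b)
\]
over the variables of equal colour, the colour of $x_a$ being $i_a$. This is the image of $\mathbf e$ in the shuffle algebra.

\begin{defn}
For $\mu\in\Z^I$, the $K$-algebra $Y_\mu(Q)$ is generated by elements $e_i(g)$, $f_i(g)$, linear in $g\in K[x]$, and by the coefficients of $\psi_i(z)=z^{\mu_i}(1+\sum_{r\ge0}\psi_{i,r}z^{-r-1})$. The relations are
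\begin{gather}
[\psi_i(z),\psi_j(w)]=0,\tag{Y1}\\
\psi_i(z)e_j(g)=e_j\big(g\,\phi_{ij}(z-x)\big)\psi_i(z),\qquad f_j(g)\psi_i(z)=\psi_i(z)f_j\big(g\,\phi_{ij}(z-x)\big),\tag{Y2}\\
f_j(g')e_i(g)-s_{ij}\,e_i(g)f_j(g')=\delta_{ij}\Res_z\, g(z)g'(z)\psi_i(z),\tag{Y3}
\end{gather}
where functions are expanded at $z=\infty$ and $\Res_z$ is the coefficient of $z^{-1}$, together with the following.
\begin{itemize}
\item[\rm(Y4)] Every linear combination of words that is killed by $\Sh$ is zero. So is the combination obtained from it by reversing the words and replacing $e$ by $f$.
\end{itemize}
\end{defn}

Up to signs and the labelling of the Cartan generators, this is the shifted double of the spherical COHA in the shuffle form used in \cite[\S2]{RSYZ}.

For the quiver with one vertex and three loops, with $\hbar_1+\hbar_2+\hbar_3=0$, we write $Y_l$ for $Y_\mu(Q)$ with $\mu=l$. Then
\begin{equation}\label{eq:phi}
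\phi(z)=\prod_{i=1}^3\frac{z+\hbar_i}{z-\hbar_i}=1+2\hbar_1\hbar_2\hbar_3z^{-3}+\cdots,
\end{equation}
and (Y4) includes the usual quadratic and cubic relations \cite{Ts}. By \eqref{eq:phi} the first two Cartan generators are central. In \cite{RSYZ} they are given fixed values. We leave them free, because the second one depends on the curve. The parameter $z_1$ of \cite{RSYZ} is restored by translating $z$.

\subsection{Simple highest weight modules}

\begin{lmm}\label{lem:simple}
Let $V=\bigoplus_{k\ge0}V_k$, with $\dim V_k<\infty$ and $V_0=K|0\rangle$. Suppose that operators $e_i,\psi_i,f_i$ of degrees $1,0,-1$ satisfy {\rm(Y1)--(Y3)}, and that
\begin{enumerate}
\item[(a)] the operators $e_i(g)$ generate $V$ from $|0\rangle$;
\item[(b)] no nonzero vector of positive degree is killed by all $f_i(g)$.
\end{enumerate}
Then {\rm(Y4)} holds, and $V$ is a simple module, determined by the eigenvalues $\psi^0_i(z)$ on $|0\rangle$.
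\end{lmm}

\pf We use the residue pairing of shuffle algebras, as in \cite{En}. Apply $f_{j_1}(g'_1),\dots,f_{j_k}(g'_k)$, in this order, to $\mathbf e|0\rangle$, where $\mathbf e$ has length $k$. By (Y3) the $a$-th operator moves to the right until it replaces one letter by a current $\psi_{j_a}(w_a)$. By (Y2) this current moves on to $|0\rangle$, multiplying each letter that it passes by $\phi$. The result is zero unless the colours match. If they do, the sum over all choices is
\[
\pm\Res_{w_k}\cdots\Res_{w_1}\frac{\Sh(\mathbf e)(w)\prod_a g'_a(w_a)\psi^0_{j_a}(w_a)}{\prod_{a<b}\fac_{j_bj_a}(w_b-w_a)}\,|0\rangle ,
\]
expanded in $|w_1|\gg\dots\gg|w_k|$. The sign depends only on the colours.

By (b), the kernel of $\Sh$ kills $|0\rangle$. This kernel is a two-sided ideal, so by (a) it kills $V$. The same formula shows that the $\psi_i^0$ determine $V$. Simplicity follows from (a) and (b).

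Relations (Y1)--(Y3) have an anti-automorphism that exchanges $e$ with $f$ and fixes $\psi$. It makes the graded dual of $V$ a module satisfying (a) and (b). This gives the second half of (Y4). \epf

The substitution $e(g(x))\mapsto f(g(-x))$, $f(g(x))\mapsto(-1)^le(g(-x))$, $\psi(z)\mapsto(-1)^l\psi(-z)$ preserves each of (Y1)--(Y4) for $Y_l$. So for $Y_l$ the lemma also holds with $e$ and $f$ exchanged, and we then call $\psi^0$ the {\it lowest weight}. The same substitution turns the modules $L^+_{\alpha,C}$ into highest weight modules.

\section{Fixed points in the DT and PT moduli spaces}\label{sec:fixed}

\subsection{Lattices}\label{ss:lattices}

Let $R=\C[x_1,x_2,x_3]$ be graded by the character lattice $\Gamma$ of $T$, with $x_i$ of weight $\hbar_i$. The monomial $t=x_1x_2x_3$ has weight zero. Each weight space of $L=R[t^{-1}]$ is free of rank one over $\C[t^{\pm1}]$. We regard $\Gamma$ as a quiver with arrows $p\to p+\hbar_i$. It triangulates the plane. In the dual tiling each $p$ is a hexagon and each arrow is an edge.

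A {\it lattice} of rank $r$ is a graded $R$-submodule $\Lambda\subset L^r$ such that each $\Lambda_p$ is free of rank $r$ over $\C[t]$. A family of lattices over a connected scheme $S$ of finite type is a graded $R\otimes\cO_S$-submodule of $L^r\otimes\cO_S$ with $S$-flat quotient, such that each $\Lambda_p$ lies between two constant $\C[t]$-lattices.

For an arrow $a:p\to q=p+\hbar_i$ we have $t\Lambda_q\subset x_i\Lambda_p\subset\Lambda_q$. So $E_a=\Lambda_q/x_i\Lambda_p$ is a vector bundle of some rank $\omega(a)\in[0,r]$, which we call the {\it label} of $a$. The labels around each triangle add up to $r$. In any family,
\begin{equation}\label{eq:rigid}
\Lambda_q=x_i\Lambda_p\ \text{ if }\omega(a)=0,\qquad \Lambda_q=t^{-1}x_i\Lambda_p\ \text{ if }\omega(a)=r .
\end{equation}

Fix a lattice $\Lambda^0$ with labels $\omega_0$. We say that $\Lambda$ is {\it asymptotic} to $\Lambda^0$ if $\Lambda_p=\Lambda^0_p$ for all but finitely many $p$. Then $\cV_p=[\Lambda^0_p]-[\Lambda_p]$ is a $K$-theory class of $T$-weight $p$, where both terms are taken modulo a common sublattice. Let $v_p$ be its rank. The labels of $\Lambda$ are
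\[
\omega_v(p\to q)=\omega_0(p\to q)+v_p-v_q .
\]
A finitely supported $v:\Gamma\to\Z$ is a {\it height function} if all $\omega_v(a)$ lie in $[0,r]$. Let $F_v$ be the moduli functor of lattices asymptotic to $\Lambda^0$ with height function $v$.

\begin{lmm}\label{lem:rank1}
If $r=1$, then $F_v$ is a reduced point for every height function $v$.
\end{lmm}

\pf The modules $t^{v_p}\Lambda_p^0$ form a lattice. By \eqref{eq:rigid}, a family is determined by a single $\Lambda_p$, and for distant $p$ this is constant. \epf

\subsection{Curves and stable pairs as lattices}

Let $\{i,j,k\}=\{1,2,3\}$ and $R_i=R[x_i^{-1}]$. Choose ideals $I_i\subset R_i$, each generated by a monomial ideal of finite colength in $\C[x_j,x_k]$. They are given by three partitions, possibly empty, and $I_C=I_1\cap I_2\cap I_3\subset R$ defines a Cohen-Macaulay curve. Identify $L^2$ with $L^3/L\cdot(1,1,1)$, and let $b_1,b_2,b_3$ be the images of the basis vectors. Put
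\[
\Lambda^0=I_C\subset L\quad\text{(DT case)},\qquad
\Lambda^0=I_1b_1+I_2b_2+I_3b_3\subset L^2\quad\text{(PT case)}.
\]

\begin{prp}\label{prp:fixed}
As a scheme, $\bigsqcup_n(\fM^\pm_{n,\beta})^T$ is the disjoint union over the curves $C$ of Theorem \ref{thm:A} of the products $\prod_\alpha\bigsqcup_vF_v$, where the factor at $\alpha$ is formed from $C\cap U_\alpha$. Every lattice asymptotic to $\Lambda^0$ is contained in $\Lambda^0$ in the DT case, and contains it in the PT case.
\end{prp}

\pf The objects have no automorphisms, so a family of fixed points is a $T$-equivariant family $s:\cO\to F$. Take one over a connected base $S$ and restrict it to a chart.

Any two of the $\hbar_i$ are independent. Hence $F$ is supported on the axes and $\coker s$ at the origin. It follows that $F[x_i^{-1}]$ is induced from a family of finite subschemes of the plane $x_i=1$, invariant under the torus $\{(\tau,\tau^{-1})\}$. The fixed scheme of this torus in the Hilbert scheme of the plane consists of the monomial ideals, and is reduced. So $F[x_i^{-1}]=(R_i/I_i)\otimes\cO_S$ for constant ideals $I_i$. The only gluing condition between charts is that their partitions match. It remains to describe the families on one chart with given $I_i$. We omit $\cO_S$ from the notation.

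In the DT case, $\ker s$ is a family of lattices asymptotic to $I_C$. Conversely, if $\Lambda$ is such a family and $\lambda\in\Lambda_p$, then $x_i^N\lambda\in I_C$ for large $N$. Hence $\lambda\in I_i$ for each $i$, and $\Lambda\subset I_C$ is a family of ideals with flat quotient.

In the PT case put $M=\bigoplus R_i/I_i$, as in \cite[\S2]{PT}. By purity, $F\to M$ is injective on fibres. So families of pairs are graded submodules $F\subset M$ with flat quotient, which contain $R\cdot(1,1,1)$ and agree with it in almost all weights. Put $\Lambda^{\max}=\sum R_ib_i$. Since $\bigcap R_i=R$, we have
\[
M/R\cdot(1,1,1)=\Lambda^{\max}/\Lambda^0 .
\]
Thus families of pairs are the families of lattices asymptotic to $\Lambda^0$ with $\Lambda^0\subset\Lambda\subset\Lambda^{\max}$.

Both inclusions hold automatically. A homogeneous element of $I_ib_i$ is $x_i^N$ times an element of $I_ib_i$ of distant weight, so it lies in $\Lambda$. For the second inclusion, the image in $L^2/\Lambda^{\max}$ of an element of $\Lambda$ is killed by a power of each $x_i$. So it suffices to show that $L^2/\Lambda^{\max}$ has no socle. In multidegree $\mathbf a\in\Z^3$ the module $\Lambda^{\max}$ is $\C^2$ if $\mathbf a\ge0$, is $\C b_i$ if only $a_i$ is negative, and is $0$ otherwise. In each case some $x_j$ maps this piece onto the next one, and is therefore injective on the quotient in multidegree $\mathbf a$. \epf

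Put $N=-[\Lambda\otimes^{\mathbf L}_R\C]$. The Koszul complex shows that its part of weight $p$ is
\begin{equation}\label{eq:N}
N_p=\sum_i[x_i\Lambda_{p-\hbar_i}]-\sum_j[tx_j^{-1}\Lambda_{p+\hbar_j}]-[\Lambda_p]+[t\Lambda_p].
\end{equation}
For $i\ne j$, the $i$-th lattice of the first sum contains the $j$-th lattice of the second. Their quotient is isomorphic to $E_a$ for the arrow $a:p+\hbar_j\to p-\hbar_i$.

On the fixed locus of $\fM^\pm_{n,\beta}$ we have
\begin{equation}\label{eq:NI}
N=\pm[\II|_\alpha].
\end{equation}
In the DT case this is clear. In the PT case it follows from $\Lambda/\Lambda^0=\coker s$, the exact sequence $0\to I_C\to\bigoplus I_i\to\Lambda^0\to0$, and the vanishing of $I_i\otimes^{\mathbf L}_R\C$.

\subsection{The components of the fixed locus}

We stay in the PT case. The labels around a triangle are $(2,0,0)$ or $(1,1,0)$ in some order. So the edges with $\omega_v=1$ form a disjoint union $\Sigma_v$ of curves in the hexagonal tiling. We call the closed curves {\it loops}, the others {\it arcs}, and the components of the complement {\it regions}.

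Let $\langle\Lambda_p\rangle$ be the class of $\Lambda_p$ up to multiplication by Laurent monomials. It is a vertex of the Bruhat-Tits tree of $PGL_2(\C((t)))$. By \eqref{eq:rigid} it is constant on each region. The classes on the two sides of a curve are adjacent, so every curve determines an edge of the tree.

\begin{lmm}\label{lem:tripod}
The configuration $\Sigma_0$ has no loops, and different arcs of $\Sigma_0$ determine different edges of the tree.
\end{lmm}

\pf Choose a monomial $x^{\mathbf a}$ of weight $p$ and write $(I_i)_p=t^{h_i}x^{\mathbf a}\C[t]$. The numbers $D_i(p)=\min(h_j,h_k)-h_i$ do not depend on this choice, and at most one of them is positive. If none is, then $\langle\Lambda^0_p\rangle$ is the class of $\C[t]^2$. If $D_i(p)=d>0$, it is the class of $\C[t]b_i+t^d\C[t]^2$. These classes form three rays with a common origin. The part of $\Sigma_0$ lying over the $d$-th edge of the $i$-th ray is the boundary of the set of hexagons $\{D_i\ge d\}$. We must show that this boundary is a single arc.

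Replace $x^{\mathbf a}$ by $x_i^Nx^{\mathbf a}$. Then $h_i$ is unchanged, while $h_j$ and $h_k$ are non-increasing in $N$ and tend to $+\infty$ as $N\to-\infty$. For $N\gg0$ we have $h_j=-a_k$ and $h_k=-a_j$, whereas $h_i\ge\max(-a_j,-a_k)$. So $D_i\le0$ for $N\gg0$.

Thus $\{D_i\ge d\}$ meets every line $p+\Z\hbar_i$ in a half-line pointing in the direction $-\hbar_i$. This set and its complement are therefore connected and infinite, and their common boundary is one arc. \epf

Outside a compact set, $\Sigma_v$ coincides with $\Sigma_0$. Call $v$ {\it admissible} if the arcs of $\Sigma_v$ join the same pairs of ends as those of $\Sigma_0$.

Fix signs $\eta_p(0)=\pm1$ that change exactly across $\Sigma_0$. The signs $\eta_p=\eta_p(v)=(-1)^{v_p}\eta_p(0)$ then change exactly across $\Sigma_v$. For a curve $\gamma$ of $\Sigma_v$ crossed by an arrow $a:p\to q$, put
\[
x_\gamma=\eta_q\,c_1(E_a)\in H^2(F_v),
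\]
using the non-equivariant Chern class.

\begin{prp}\label{prp:tower}
The functor $F_v$ is nonempty if and only if $v$ is admissible. In that case it is an iterated $\PP^1$-bundle with one stage for each loop. The bundles $\Lambda_p/t\Lambda_p$ have trivial Chern classes. The class $x_\gamma$ does not depend on $a$ and vanishes for arcs, and
\[
H^*(F_v)=\bigotimes_{\text{loops }\gamma}\C[x_\gamma]/(x_\gamma^2).
\]
\end{prp}

\pf If $\Lambda\in F_v$, the edge of the tree determined by an arc of $\Sigma_v$ can be read off at either end. By Lemma \ref{lem:tripod} the two ends belong to one arc of $\Sigma_0$. So $v$ is admissible.

Suppose conversely that $v$ is admissible. The two sides of each arc agree, outside a compact set, with the two sides of the corresponding arc of $\Sigma_0$. So the unbounded regions of $\Sigma_v$ correspond bijectively to the regions of $\Sigma_0$, and adjacency is preserved. On these regions the class $\langle\Lambda_p\rangle$ is prescribed by $\Lambda^0$.

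By \eqref{eq:rigid}, a family in $F_v$ amounts to a choice of class on each bounded region, such that the classes on the two sides of each loop are adjacent. Indeed, $v_p$ selects $\Lambda_p$ within its class, and the required inclusions then hold. Make these choices from the outside inwards. Crossing a loop from a hexagon $q$ means choosing a line in $\Lambda_q/t\Lambda_q$. This exhibits $F_v$ as an iterated $\PP^1$-bundle.

If $t\Lambda_q\subset\Lambda'\subset\Lambda_q$, then $\Lambda_q/t\Lambda_q$ and $\Lambda'/t\Lambda'$ have the same class in $K$-theory. So all these bundles have the trivial class. In particular $c_1(E_a)$ alternates in sign along a curve, as does the sign $\eta$ at the head of $a$, and $x_\gamma$ is well defined. For an arc, both adjacent lattices are constant. The last claim is the projective bundle formula. \epf

Theorem \ref{thm:smooth} follows from Propositions \ref{prp:fixed} and \ref{prp:tower}.

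\section{Raising and lowering operators}\label{sec:operators}

We fix one chart and one curve, so that $\Lambda^0$ has rank one (DT) or two (PT). Put $H_v=H^*(F_v)\otimes K$, and $H_v=0$ if $v$ is not a height function.

\subsection{Hecke correspondences}

Let $v$ and $v'=v+\delta_p$ be height functions, where $\delta_p$ is the indicator function of $p$. The Hecke correspondence is
\[
F_v\xleftarrow{\ \pi\ }Z=\{(\Lambda,\Lambda')\mid\Lambda'\subset\Lambda\}\xrightarrow{\ \pi'\ }F_{v'} .
\]
It carries the line bundle $\cL=\Lambda_p/\Lambda'_p$, with equivariant Chern class $p+\ell$, where $\ell\in H^2(Z)$. For a power series $G(u)$ we will define
\begin{equation}\label{eq:EF}
\sE_p[G]=\pm\pi'_*\big(G(\ell)\,\pi^*(\cdot)\big):H_v\to H_{v'},\qquad
\sF_p[G]=\pm\pi_*\big(G(\ell)\,\pi'^*(\cdot)\big):H_{v'}\to H_v .
\end{equation}
In rank one all three spaces are points, and we take both signs to be $+$. The rest of this subsection fixes the signs in rank two.

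Let $P$ be the hexagon $p$. Passing from $v$ to $v'$ lowers the labels of the three arrows entering $p$ and raises those of the three arrows leaving it. So $\Sigma_{v'}$ is the symmetric difference of $\Sigma_v$ and $\partial P$. Call the six other edges at the corners of $P$ its {\it spokes}. At each corner the labels (entering, leaving, spoke) of $v$ are $(2,0,0)$, $(1,1,0)$ or $(1,0,1)$. There are two cases.
\begin{itemize}
\item All spokes have label $0$. Then the move creates or erases the loop $\partial P$. We put $k=0$.
\item Otherwise $\Sigma_v$ runs along $P$ in $k\ge1$ disjoint {\it strands}, each of which begins and ends with an entering edge. Likewise $\Sigma_{v'}$ has $k$ strands, each of which begins and ends with a leaving edge.
\end{itemize}
The surface
\[
\Omega=\big(\Sigma_v\times[0,\tfrac12]\big)\cup\big(P\times\{\tfrac12\}\big)\cup\big(\Sigma_{v'}\times[\tfrac12,1]\big)
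\]
is a cobordism from $\Sigma_v$ to $\Sigma_{v'}$. It is oriented as the boundary of the set where $\eta=-1$.

The Frobenius algebra $A=K[x]/(x^2)$, with trace $1\mapsto0$, $x\mapsto1$, defines a two-dimensional topological field theory \cite{Kh}. It assigns $A$ to a circle. A connected surface of genus zero with $a$ incoming and $b$ outgoing circles acts by the multiplication $A^{\otimes a}\to A$, followed by the adjoint $\Delta_b:A\to A^{\otimes b}$ of the multiplication. Elements of $A$ may be inserted on any component of a surface. Evaluating on $1$ and $x$ gives
\begin{equation}\label{eq:Delta}
\Delta_b(G(x))=\Res_{u=0}\,G(u)\,u^{-2}\prod_{j=1}^b(u+x_j),\qquad b\ge0 .
\end{equation}

To deal with arcs, join the two ends of each arc of $\Sigma_0$ by a marked point at infinity. Then every $\Sigma_v$ becomes a union of oriented circles. Any one computation changes only finitely many of them, and we discard the remaining marked circles. Multiplication by $x$ at all the marked points commutes with our cobordisms, so its image is preserved by them. This image is zero if some circle has two marked points, that is, if $v$ is not admissible. Otherwise it is the tensor product of one copy of $A$ for each loop. By Proposition \ref{prp:tower}, in both cases it is $H_v$, with $x$ on a curve $\gamma$ acting as $x_\gamma$.

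Put $\eta=\eta_p(v)$. Let $\Omega[G]:H_v\to H_{v'}$ be the map given by $\Omega$ with $G(\eta x)$ inserted on $P$. Let $\overline\Omega[G]:H_{v'}\to H_v$ be the map given by its mirror image.

\begin{lmm}\label{lem:hecke}
Let $v$ and $v'$ be admissible. Then $Z$ is smooth, projective and connected, and $H^*(Z)$ is generated by $\ell$ together with the image of either one of $\pi^*$ and $\pi'^*$. Up to signs independent of $G$, the maps $\Omega[G]$ and $\overline\Omega[G]$ are the convolutions in \eqref{eq:EF}.
\end{lmm}

\pf Let $k=0$. Then $Z$ is the one of $F_v,F_{v'}$ with the additional loop, and it is a $\PP^1$-bundle over the other. We have $\ell=\eta x_{\partial P}$. Pullback is the unit of $A$, and pushforward is the trace up to sign.

Let $k\ge1$. The regions of $\Sigma_v$ behind the strands all lie in one region of $\Sigma_{v'}$. If two different arcs of $\Sigma_v$ met $P$, the unbounded regions behind them would carry different classes by Lemma \ref{lem:tripod}, and $F_{v'}$ would be empty. So at most one arc meets $P$.

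The lattice $\Lambda'_p$ has colength one in $\Lambda_p$ and must contain each $x_i\Lambda_{p-\hbar_i}$. This is automatic for an entering arrow of label $2$, and it forces equality for one of label $1$. So $\pi$ embeds $Z$ as the locus where the regions behind the strands carry the same class. In the construction of $F_v$ this replaces the choices for the loops meeting $P$ by a single choice, or by none if an arc meets $P$.

Hence $Z$ is an iterated $\PP^1$-bundle. The map $\pi^*$ is the surjection that identifies the classes $x_\gamma$ of all curves meeting $P$, and their common image is $\eta\ell$. The same holds for $\pi'$. On an iterated bundle the product of the loop classes has integral $\pm1$. So up to sign the pullbacks are multiplication maps and the pushforwards are their adjoints, with the variable of an arc set to zero.

It remains to see that the component of $\Omega$ containing $P$ has genus zero. It retracts onto the union of $P$ and the curves meeting it, which is a connected subset of the sphere with Euler characteristic $1-k$. The complement of this subset consists of $k+1$ discs. They are the far sides of the curves of $\Sigma_v$ and of $\Sigma_{v'}$ that meet $P$. So the surface has $k+1$ boundary circles and Euler characteristic $1-k$, as required. \epf

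Let $k^\pm$ be the number of indices $i$ with $\eta_{p\pm\hbar_i}=-1$. We fix the signs in \eqref{eq:EF} by
\begin{equation}\label{eq:signs}
\sE_p[G]=\eta^{k^-}\,\Omega[G],\qquad \sF_p[G]=\eta^{k^++1}\,\overline\Omega[G].
\end{equation}
A strand contains an odd number of edges of $P$. So it ends in exactly one of the three alternate spokes $p+\hbar_i\to p-\hbar_{i+1}$. Adding the labels of these spokes gives $k\equiv k^++k^-\pmod2$. Thus the product of the two signs in \eqref{eq:signs} is $\eta^{k+1}$.

\subsection{Commutation relations of the convolution operators}

Put $\Psi_p(u)=c(p+u;N_p)$. Put $\kappa_{pq}=-1$ if $p=q$ or if $\Gamma$ has an arrow $q\to p$, and $\kappa_{pq}=1$ otherwise. In a product of one $\sE$ and one $\sF$, the symbol $[G]$ for a series $G(u,u')$ means that $u$ is inserted in $\sE$ and $u'$ in $\sF$.

\begin{prp}\label{prp:bare}
On $H_v$ we have
\[
(\sF_q\sE_p-\kappa_{pq}\,\sE_p\sF_q)[G]=\delta_{pq}\Res_{u=0}G(u,u)\Psi_p(u).
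\]
\end{prp}

\pf {\it Rank one.} If $p$ and $q$ are neighbours, both products vanish, since the label between them would change by $2$. If they are distinct and not neighbours, the two moves are independent.

Let $p=q$. There are $2d$ arrows at $p$, with $d=3$, and they alternately enter and leave. By \eqref{eq:N},
\begin{equation}\label{eq:order}
\Psi_p(u)=u^{o_p},\qquad o_p=d-1-\sum_{a\text{ at }p}\omega_v(a).
\end{equation}
The labels of two consecutive arrows add up to at most $1$. So $o_p\ge-1$, with equality exactly when all entering labels or all leaving labels are $1$. In that case exactly one of $v\pm\delta_p$ is a height function, and both sides are $G(0,0)$. Otherwise neither is, and both sides vanish.

\smallskip
{\it Rank two, $p\neq q$.} An edge affected by both moves is changed twice in the same direction. So if $v+\delta_p-\delta_q$ is a height function, then so are $v+\delta_p$ and $v-\delta_q$. If $p$ and $q$ are not neighbours, their hexagons are disjoint, and both the cobordisms and the signs commute.

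If they are neighbours, their common edge has labels $2,1,0$ or $0,1,2$ in succession. So it belongs only to the intermediate configuration. Shrink the wall over this edge to zero height. In either order we obtain the same surface, in which the two hexagons lie side by side at one level. So the cobordisms commute.

The common edge has label $1$ in $v-\delta_q$, so the signs $\eta$ of the two moves are opposite. If the arrow is $q\to p$, exchanging the order changes both the parity of $k^-$ at $p$ and that of $k^+$ at $q$. The sign \eqref{eq:signs} of the product therefore changes. If the arrow is $p\to q$, neither parity changes. This gives the factor $\kappa_{pq}$.

\smallskip
{\it Rank two, $p=q$.} Suppose first that neither $v+\delta_p$ nor $v-\delta_p$ is a height function. Then some entering arrow and some leaving arrow have label $0$. In \eqref{eq:N} one term of the first sum cancels $[\Lambda_p]$, and one term of the second cancels $[t\Lambda_p]$. The remaining two indices $i$ can be matched with the remaining two indices $j$ so that $i\ne j$. So $N_p$ is the class of a vector bundle, $\Psi_p$ is a polynomial, and both sides vanish.

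Suppose now that a move is possible, with invariants $k$ and $\eta$. By \eqref{eq:N}, $N_p$ is the sum of the bundles $E_a$ of three alternate spokes, minus $\Lambda_p/t\Lambda_p$. Let $\gamma_1,\dots,\gamma_k$ be the curves of $\Sigma_v$ containing the strands. Whichever the direction of the move, the last edge of the $j$-th strand has $c_1(E_a)=\eta x_{\gamma_j}$, and the adjacent spoke has the opposite class. Hence
\[
\Psi_p(u)=u^{-2}\prod_{j=1}^k(u+\eta x_{\gamma_j}).
\]

Assume that $\partial P$ is not a loop of $\Sigma_v$. Then only one direction is possible. The move followed by its inverse is obtained from $\Sigma_v\times[0,1]$ by removing a disc over each strand and gluing in a sphere with $k$ holes. By \eqref{eq:Delta} this surface acts by multiplication by
\[
\Res_{u=0}G(\eta u,\eta u)\,u^{-2}\prod_j(u+x_{\gamma_j})=\eta^{k+1}\Res_{u=0}G(u,u)\Psi_p(u).
\]
The signs \eqref{eq:signs} cancel the factor $\eta^{k+1}$.

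Finally let $\partial P$ be a loop of $\Sigma_v$, so that $\Psi_p=u^{-2}$. Both products erase this loop and create it again, with opposite values of $\eta$. Write $x$ and $x'$ for insertions on the first and the second disc. The sum of the two products is this pair of discs with the insertion
\[
\eta\, G(\eta x,\eta x')-\eta\, G(-\eta x',-\eta x)=(G_{10}+G_{01})(x+x'),
\]
where $G_{10},G_{01}$ are the linear coefficients of $G$. The two discs with the insertion $x+x'$ act as the identity of $A$. Since $G_{10}+G_{01}=\Res_{u=0}G(u,u)u^{-2}$, the proof is complete. \epf

\subsection{Action of the shifted Yangian}\label{ss:action}

For later use we write the formulas for a general symmetric quiver $Q$. Then $\Gamma$ has vertices $p=(i,\tau)$, with $i\in I$ and $\tau$ a character of the torus. It has an arrow $(i,\tau)\to(j,\tau+\hbar_a)$ for each $a:i\to j$. In formulas $p$ stands for $\tau$. Let $\cV_i$ be the sum of the $\cV_p$ over the vertices $p$ of colour $i$. Let $\psi_i^0(z)$ be the product of the $\Psi_p(z-p)$ over these vertices, for $v=0$. Put
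\[
\Phi_i^+(z)=\frac{\psi_i^0(z)\,c(z;\cV_i)}{\prod_{a:j\to i}c(z-\hbar_a;\cV_j)},\qquad
\Phi_i^-(z)=\frac{\prod_{a:i\to j}c(z+\hbar_a;\cV_j)}{c(z;\cV_i)},\qquad
\psi_i=\Phi_i^+\Phi_i^- .
\]
In the present case $I$ is a point, and $\psi(z)=c(z;N)$ by \eqref{eq:N}.

Split each factor of $\Phi_i^\pm$ according to the vertices of $\Gamma$. For $p$ of colour $i$, define $U_p^\pm$ by deleting from $\Phi_i^\pm$ the factors centred at $z=p$. These are the power of $z-p$ in $\psi_i^0$, the factor $c(z;\cV_p)$, and the factors attached to the arrows of $\Gamma$ at $p$. Then $U_p^\pm(p+u)$ is an invertible power series in $u$, and
\begin{equation}\label{eq:factor}
\psi_i(z)=U_p^+(z)\,U_p^-(z)\,\Psi_p(z-p).
\end{equation}
Define
\begin{equation}\label{eq:ef}
e_i(g)=\sum_p\sE_p\big[(g\,U_p^+)(p+u)\big],\qquad f_i(g)=\sum_p\sF_p\big[(g\,U_p^-)(p+u)\big],
\end{equation}
where $p$ runs over the vertices of colour $i$. In both formulas $\cV$ is pulled back to $Z$ by $\pi$, that is, from the larger lattice. The sums are finite on each $H_v$, because the moduli spaces are of finite type. For the Hilbert scheme of $\C^3$ these are the formulas of \cite[\S5.2]{RSYZ} with the factors of weight zero left out.

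\begin{prp}\label{prp:relations}
The operators \eqref{eq:ef} and $\psi_i(z)$ satisfy {\rm(Y1)--(Y3)} on $\bigoplus_vH_v$.
\end{prp}

\pf Relation (Y1) is clear. On $Z$ we have $\pi'^*\cV=\pi^*\cV+\cL$, so (Y2) follows from the projection formula.

For (Y3), compare the terms of $f_je_i$ and $e_if_j$ indexed by $p$ and $q$. Put $\xi=p+u$ and $\xi'=q+u'$, and let $\cL,\cL'$ be the corresponding line bundles. By the projection formula we can express all inserted classes through $\xi,\xi'$ and the class $\cV$ on the source $F_v$. Apart from $g(\xi)g'(\xi')$, the insertions in $\sF_q\sE_p$ and in $\sE_p\sF_q$ are respectively
\[
D=U_p^+(\xi;\cV)\,U_q^-(\xi';\cV+\cL-\cL'),\qquad D'=U_p^+(\xi;\cV-\cL')\,U_q^-(\xi';\cV-\cL').
\]
The ratio $D/D'$ is obtained from
\[
\frac{(\xi-\xi')^{\delta_{ij}}}{\prod_{a:j\to i}(\xi-\xi'-\hbar_a)}\cdot\frac{\prod_{a:j\to i}(\xi'-\xi+\hbar_a)}{(\xi'-\xi)^{\delta_{ij}}}
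\]
by deleting the factors that vanish at $u=u'=0$. The factors cancel in pairs, each pair contributing $-1$. One pair is deleted if $\kappa_{pq}=-1$, and none otherwise. So $D=s_{ij}\kappa_{pq}D'$, and the left side of (Y3) is
\[
\sum_{p,q}(\sF_q\sE_p-\kappa_{pq}\sE_p\sF_q)\big[g(\xi)g'(\xi')D\big].
\]
For $p=q$ and $u=u'$ we have $D=(U_p^+U_p^-)(\xi;\cV)$. By Proposition \ref{prp:bare} and \eqref{eq:factor}, the sum equals $\delta_{ij}\sum_p\Res_{z=p}gg'\psi_i$. On $H_v$ the function $\psi_i$ is rational, with poles only at the points $p$. The residue theorem gives (Y3). \epf

\subsection{Irreducibility}

\begin{lmm}\label{lem:cartan}
The eigenvalue of $\psi(z)$ on $H_v$ determines $v$ and the three partitions. The coefficients of $\psi(z)$ generate the ring $H_v$.
\end{lmm}

\pf The eigenvalue determines the character of $N$ in $\Z[\Gamma]$. Write $q_i$ for the character $\hbar_i$ and put $\Theta=\prod(1-q_i)$. By \eqref{eq:NI}, modulo $\Theta$ we have
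\[
\pm N\equiv1-\sum_i(1-q_j)(1-q_k)\sum_{(a,b)}q_j^aq_k^b ,
\]
where $(a,b)$ runs over the boxes of the $i$-th partition. Setting $q_i=1$ recovers the multiset of the numbers $a-b$, and hence that partition. The character of $N$ differs from its value at $v=0$ by $\Theta$ times the character of $\cV$. So $v$ is determined as well.

Next, $\log(\psi/\psi^0)$ is the signed sum of $\log\phi(z-\xi)$ over the Chern roots $\xi$ of $\cV$. By \eqref{eq:phi} its coefficients span the classes $\sum g(\xi)$ with $g\in K[x]$. Take $g$ to agree to high order with $x-p$ at $p$, and with $0$ at the other points of the support of $v$. This gives the non-equivariant class $c_1(\cV_p)$. Each $x_\gamma$ is a difference of two such classes. \epf

\begin{prp}\label{prp:simple}
The space $\bigoplus_vH_v$ is a simple $Y_{-1}$-module with highest weight $\psi^0$ in the DT case. It is a simple $Y_1$-module with lowest weight $\psi^0$ in the PT case.
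\end{prp}

\pf Grade by $\sum|v_p|$. By Proposition \ref{prp:relations}, it suffices to check conditions (a) and (b) of Lemma \ref{lem:simple}, with $e$ and $f$ exchanged in the PT case.

Let $v\ne0$ and $\Lambda\in F_v$. The arrows act nilpotently on the finite-dimensional module $\Lambda^0/\Lambda$ or $\Lambda/\Lambda^0$. So there is a lattice that differs from $\Lambda$ in length one and is closer to $\Lambda^0$. Thus $F_v$ is the union of the images of finitely many Hecke correspondences with components of lower degree. These images are closed and $F_v$ is irreducible. So one correspondence $Z$ maps onto $F_v$. Call its projections $\rho:Z\to F_v$ and $\rho'$.

Since $\rho$ is a surjection of smooth projective varieties, $\rho^*$ is injective and $\rho_*$ is surjective. By Lemma \ref{lem:hecke} and the invertibility of $U_p^\pm$, the classes $(gU_p^\pm)(p+\ell)\cdot\rho'^*y$ span $H^*(Z)\otimes K$. Applying $\rho_*$ proves (a), by induction on the degree.

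Suppose that $h\in H_v$ is killed by all operators that lower the degree. Then $\rho^*h$ is orthogonal to all of these spanning classes, so $h=0$. By (Y2) the common kernel of these operators is stable under $\psi(z)$. By Lemma \ref{lem:cartan} it is therefore the sum of its intersections with the spaces $H_v$. This proves (b). \epf

\subsection{Proof of Theorem \ref{thm:A}}

By Lemma \ref{lem:rank1} and Propositions \ref{prp:fixed} and \ref{prp:tower}, the fixed components are smooth and simply connected. Proposition \ref{prp:loc} and the K\"unneth formula give
\[
V_\beta^\pm\cong\bigoplus_CV_C,\qquad V_C=\bigotimes_\alpha\Big(\bigoplus_vH_v\Big),
\]
compatibly with cup products by tautological classes. Let $Y^\alpha_{\pm1}$ act on the factor $\alpha$ by \eqref{eq:ef}. By \eqref{eq:NI} the Cartan current is the stated one. Proposition \ref{prp:simple} now gives (1) and the decomposition in (2). Conditions (a) and (b) of Lemma \ref{lem:simple} pass to tensor products, so each $V_C$ is simple. By Lemma \ref{lem:cartan} the $V_C$ are pairwise non-isomorphic.

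For (3), take another action with the same Cartan currents. Their joint generalized eigenspaces are the cohomology groups of the fixed components. Consider a nonzero block of the operators $e_\alpha(g)$ between two of these spaces. By (Y2) and \eqref{eq:phi}, the polynomials $g$ for which the block vanishes form a nonzero proper ideal of $K[x]$. On the quotient, conjugation by $\psi_\alpha(z)$ acts as $\phi(z-x)$. So the two eigenvalues of $\psi_\alpha(z)$ differ by a factor $\phi(z-p)$, and necessarily $p\in\Gamma$. The other currents have equal eigenvalues on the two spaces.

By the proof of Lemma \ref{lem:cartan}, the two components have the same curve, and their height functions differ by $\delta_p$ at $\alpha$. The same argument applies to $f_\alpha$. So the new action preserves each $V_C$ and is compatible with its grading.

The degree zero part of $V_C$ then generates a submodule that has $\bigotimes_\alpha L^\pm_{\alpha,C}$ as a quotient. This quotient has the same graded dimension as $V_C$, so it is isomorphic to $V_C$. An isomorphism between the two actions commutes with the Cartan currents. By Lemma \ref{lem:cartan} it is multiplication by an invertible class on each fixed component. \epf

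\section{Perverse coherent systems on $X_{m,n}$}\label{sec:pcs}

To prove Theorem \ref{thm:B} we show that in every chamber the fixed points are lattices of rank one. We take $\nu=1$ until the end of the section.

\subsection{Graded modules}

Write the singularity as $x_+x_-=y_1^my_2^n$, and put $B=\C[y_1,y_2]$ and $t=y_1y_2$. A toric resolution is given by a sequence $u_j\in\{y_1,y_2\}$, $j\in\Z+\frac12$, of period $m+n$. Its quiver $Q_u$ \cite[\S1.2]{Na} has vertex set $\Z/(m+n)$. It has arrows $h_j^+:j-\frac12\to j+\frac12$, opposite arrows $h_j^-$, and a loop at $k$ when $u_{k-1/2}=u_{k+1/2}$.

A $T$-graded module over the Jacobi algebra is the same as a chain $(M_k)_{k\in\Z}$ of $B$-modules, graded by $\deg y_1=-\deg y_2=1$, with homogeneous $B$-linear maps $h_j^\pm$ satisfying $h_j^\pm h_j^\mp=u_j$. A loop acts by the variable different from $u_{k\pm1/2}$. The central elements $x_\pm$ are the composites of $m+n$ consecutive maps $h^\pm$. From now on all modules are graded.

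The quiver $\Gamma$ of \S\ref{ss:action} has a vertex for each $k\in\Z$ and each degree. It has no loops, and at most one arrow joins any two vertices. It tiles the plane by oriented cycles, each of which acts as $t$ \cite[\S1.2]{Na}. So the definitions of \S\ref{ss:lattices} and Lemma \ref{lem:rank1} apply to its lattices of rank one.

For a sequence of signs $\epsilon_j$, let $\Lambda^\epsilon$ be the chain with $\Lambda^\epsilon_k=B$ and
\[
(h_j^+,h_j^-)=(1,u_j)\ \text{ if }\epsilon_j=+,\qquad (h_j^+,h_j^-)=(u_j,1)\ \text{ if }\epsilon_j=- .
\]
It is a lattice in $L^\epsilon=\Lambda^\epsilon[t^{-1}]$. Call $k$ a {\it peak} if $(\epsilon_{k-1/2},\epsilon_{k+1/2})=(-,+)$, and a {\it valley} if this pair is $(+,-)$. For $\epsilon_j=\mathrm{sgn}\,j$ we have $\Lambda^{\rm sgn}=P_0$.

A {\it modification} of a module $E^0$ is a module $E$ with an isomorphism to $E^0$ in the quotient category by finite-dimensional modules. It is {\it $\zeta$-stable} if $\zeta<0$ on its nonzero finite-dimensional submodules and $\zeta>0$ on its nonzero finite-dimensional quotients. All the bijections below hold for flat families over local Artinian rings, since over such a ring a fibrewise injection of flat modules has flat cokernel. This is enough to detect reducedness.

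Put $J=P_0[t^{-1}]$ if $\zeta(\delta)<0$, and $J=P_0[x_+^{-1}]\oplus P_0[x_-^{-1}]$ if $\zeta(\delta)>0$. Then $J/P_0$ is $L^{\rm sgn}/\Lambda^{\rm sgn}$ in the first case and $\Lambda^{-\rm sgn}$ in the second.

\begin{lmm}\label{lem:modif}
The $T$-fixed points of $\fM_\zeta$ correspond bijectively to the $\zeta$-stable modifications of $J/P_0$.
\end{lmm}

\pf A fixed point is a graded stable system $(F,s)$. By Borel's fixed point theorem its stability can be tested on graded submodules.

Let $G$ be finite-dimensional. On each summand of $J$ a central element acts invertibly, and this element is nilpotent on $G$. So all $\Ext$ groups between $J$ and $G$ vanish. Also $\Ext^i(G,P_0)=0$ for $i\le2$, because the Jacobi algebra is 3-Calabi-Yau. Hence morphisms from $J$, and morphisms to $J/P_0$, lift uniquely from the quotient category.

To $(F,s)$ attach the pushout $E=(F\oplus J)/P_0$. Conversely, a modification $E$ has canonical maps $J\to E\to J/P_0$ whose composite is the projection. The kernel $F$ of the second map and the restriction $s$ of the first to $P_0$ give the inverse construction. The finite-dimensional submodules of $E$ are the submodules of $F$, and its finite-dimensional quotients are the quotients of $\coker s$. \epf

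\subsection{Reflections}

Write $\zeta_k=\theta_{k+1/2}-\theta_{k-1/2}$. Genericity means that the real numbers $\theta_j$ are distinct. Fix a vertex $i$ of $Q_u$, where $m+n\ge2$. A prime on $u$, $\theta$ or $\epsilon$ means that the entries $k\pm\frac12$ are exchanged for all $k\equiv i$, and $\zeta'$ is the stability condition given by $\theta'$.

We use reflection functors in the manner of \cite{BGP}. For all $k\equiv i$ replace $M_k$ by
\[
M'_k=\coker\big((h^-,-h^+):M_k\to M_{k-1}\oplus M_{k+1}\big).
\]
The maps into $M_k'$ are the canonical ones. The maps to $M_{k-1}$ and $M_{k+1}$ send $(a,b)$ to $u_{k+1/2}a+h^-h^-b$ and $h^+h^+a+u_{k-1/2}b$ respectively. The result $\sR M$ is a module for $u'$.

Say that $M$ is {\it injective at $i$} if the maps $M_k\to M_{k-1}\oplus M_{k+1}$ are injective for $k\equiv i$. Say that it is {\it surjective at $i$} if the maps $M_{k-1}\oplus M_{k+1}\to M_k$ are surjective. The functor $\sR$ is an exact equivalence from modules injective at $i$ to modules surjective at $i$, with inverse given by kernels. For finite-dimensional $G$ injective at $i$ we have $\zeta'(\sR G)=\zeta(G)$. If no $k\equiv i$ is a valley, then one of the two maps out of $\Lambda_k^\epsilon$ is the identity, and the formulas give $\sR\Lambda^\epsilon=\Lambda^{\epsilon'}$.

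\begin{lmm}\label{lem:reflect}
Suppose that $\zeta_i>0$ and that $E^0$ is injective at $i$. Then $\sR$ is a bijection from the $\zeta$-stable modifications of $E^0$ to the $\zeta'$-stable modifications of $\sR E^0$.
\end{lmm}

\pf For a modification $E$ of $E^0$, the kernels of the maps $E_k\to E_{k-1}\oplus E_{k+1}$ form a finite-dimensional submodule supported at $i$. It vanishes if $E$ is stable. Dually, since $\zeta'_i<0$, a stable modification of $\sR E^0$ is surjective at $i$. It remains to compare the stability of $E$ and of $\sR E$, for $E$ injective at $i$.

Stability is violated by a submodule $G\subset E$ of finite dimension or of finite codimension. Since $\zeta_i>0$, such a $G$ still violates it after each $G_k$ with $k\equiv i$ is enlarged to the preimage of $G_{k-1}\oplus G_{k+1}$. Then $E/G$ is injective at $i$. Since $\zeta_i'<0$, a destabilizing $G'\subset\sR E$ remains so after each $G'_k$ is shrunk to the image of $G'_{k-1}\oplus G'_{k+1}$. Then $G'$ is surjective at $i$. Submodules of these two kinds correspond under $\sR$, with equal values of $\zeta$ and $\zeta'$. \epf

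We have $\theta_{j+m+n}=\theta_j+\zeta(\delta)$. So finitely many exchanges, each removing inversions, make $\theta$ monotone. It becomes decreasing if $\zeta(\delta)<0$ and increasing if $\zeta(\delta)>0$. Let $\sigma(j)$ be the original position of the entry that ends up at $j$. With upper signs for $\zeta(\delta)<0$ and lower signs for $\zeta(\delta)>0$, put
\[
Q_\zeta=Q_{u\circ\sigma},\qquad \epsilon_j=\pm\,\mathrm{sgn}\,\sigma(j).
\]
In these terms $\alpha_i^\zeta=\pm\alpha(\sigma(i-\frac12),\sigma(i+\frac12))$. Here $\alpha(a,b)=-\alpha(b,a)$ is the sum of the simple roots $\alpha_k$ over $a<k<b$.

\begin{prp}\label{prp:chamber}
The scheme $\fM_\zeta^T$ consists of reduced points, which correspond to the lattices for $Q_\zeta$ that are asymptotic to $\Lambda^\epsilon$. All of these lie in $\Lambda^\epsilon$, and $\Lambda^\epsilon$ itself corresponds to $F=0$.
\end{prp}

\pf Start from Lemma \ref{lem:modif} and perform the exchanges one at a time. Each involves two entries that are still in their original order.

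Let $\zeta(\delta)<0$. Each exchange has $\zeta_i>0$. It involves no valley, since in the sequence $\mathrm{sgn}$ no $+$ precedes a $-$. By Lemma \ref{lem:reflect} we arrive at the modifications $E$ of $L^\epsilon/\Lambda^\epsilon$, with all $\zeta_k<0$. The map $L^\epsilon\to E$ lifts from the quotient category, as in Lemma \ref{lem:modif}. Stability says that $E$ has no nonzero finite-dimensional quotient, that is, that this map is onto. Its kernel is the required lattice.

Let $\zeta(\delta)>0$. Each exchange has $\zeta_i<0$ and involves no peak. So it is the inverse of an exchange to which Lemma \ref{lem:reflect} applies. We arrive at the modifications $E$ of $\Lambda^\epsilon$, with all $\zeta_k>0$. Stability now says that the lifted map $E\to L^\epsilon$ is injective. Its image is the required lattice.

Reducedness follows from Lemma \ref{lem:rank1}. The lattices lie in $\Lambda^\epsilon$ because $B[t^{-1}]/B$ has no nonzero finite-dimensional submodule. \epf

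\subsection{Proof of Theorem \ref{thm:B}}

By Propositions \ref{prp:chamber} and \ref{prp:loc}, the localized cohomology has a basis indexed by the height functions for $\Lambda^0=\Lambda^\epsilon$. Define $\Psi_p$ by \eqref{eq:order}, where now $d=3$ at the vertices with a loop in $Q_\zeta$ and $d=2$ at the others. Then
\begin{equation}\label{eq:linear}
o_p(v)=o_p(0)+\sum_{p\to q}v_q-\sum_{q\to p}v_q ,
\end{equation}
which gives \eqref{eq:factor}.

We compute $o_p(0)$ at a vertex $p$ where $\Lambda^\epsilon_k=B$ has degree $c$. Arrows acting by $1$ have label $0$. An arrow acting by $y_1$ has label $1$ exactly when it enters $p$ and $c\le0$, or leaves $p$ and $c<0$. For $y_2$ the inequalities are reversed. It follows that $o_p(0)=0$ unless $c=0$ and $k$ is a peak or a valley. At a peak the value is $-1$, and at a valley it is $1$. Hence $\psi_i^0$ is rational, and
\[
\deg\psi_i^0=-\tfrac12\sum_{k\equiv i}(\epsilon_{k+1/2}-\epsilon_{k-1/2}).
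\]
This is minus the coefficient of $\alpha_0$ in $\alpha_i^\zeta$, which is $-\chi(\cO_X,S_i)$.

The rank one case of Proposition \ref{prp:bare}, and Proposition \ref{prp:relations}, apply without change. So the operators \eqref{eq:ef} satisfy (Y1)--(Y3) for $Y_\mu(Q_\zeta)$.

The currents $\psi_i$ separate the fixed points. To see this, let $k$ be the last position in the chain at which two height functions differ. Let $w\ne0$ be their difference there, as a function of the degree. Since $h^-h^+$ has degree $\pm1$, formula \eqref{eq:linear} shows that at position $k+1$ their orders $o_p$ differ by the difference of two distinct translates of $w$. This is nonzero.

The proof of Proposition \ref{prp:simple} now shows that (Y4) holds, and that the module is simple with highest weight vector $F=0$.

The class $[E]-[E^0]$ starts as $[F]$, is transformed linearly by each reflection, and ends as $\pm\cV$. So the $\cV_i$ are restrictions of combinations of tautological bundles twisted by characters, and $e_i$ adds $\alpha_i^\zeta$ to the dimension vector.

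For general $\nu$, a family fixed by $\tilde T$ is a direct sum of $\nu$ graded systems of rank one. It is stable exactly when each summand is. So the fixed scheme is the $\nu$-th power of the one above. The argument applies to $\nu$ disjoint copies of $\Gamma$, with weights translated by the $\nu$ framing parameters. This multiplies the shift by $\nu$. \epf

\appendix
\section{Localization in critical cohomology}

\subsection{The case of a smooth fixed locus}

Let $\C^*$ act on a variety $M$, with attracting scheme $M^{\rm att}$ and natural maps $M^{\C^*}\xrightarrow{a}M^{\rm att}\xrightarrow{b}M$. The functor $a^!b^*$ is called hyperbolic localization. We use the theorem of Richarz \cite{Ri} that, on equivariant complexes, it commutes with the vanishing cycle functor of an invariant function. The following statement is a special case of the results of Descombes \cite{De}. We include the short proof, which needs no comparison of orientations.

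\begin{prp}\label{prp:loc}
Let a torus $T$ act linearly on a quasi-projective scheme $M$, and let $\varphi$ be an equivariant constructible complex on $M$. Suppose that each fixed point has an invariant neighbourhood $\Crit(f)\subset U$, where $U$ is a smooth $T$-variety and $f$ is invariant, on which $\varphi$ is the complex of vanishing cycles of $f$, up to a shift and a local system of rank one. If $M^T$ is smooth and its components are simply connected, then
\[
H_T^*(M,\varphi)\otimes_{H_T^*(\mathrm{pt})}K\cong H^*(M^T)\otimes K
\]
as modules over $H_T^*(M)$.
\end{prp}

\pf Choose $\C^*\subset T$ with the same fixed scheme as $T$. By the localization theorem, the natural maps
\[
H_T^*(M,\varphi)\longrightarrow H_T^*(M^{\rm att},b^*\varphi)\longleftarrow H^*_T(M^T,a^!b^*\varphi)
\]
become isomorphisms over $K$. They are linear over $H_T^*(M)$.

On a chart, the hyperbolic localization of the constant sheaf of $U$ is a shifted constant sheaf on $U^{\C^*}$. So $a^!b^*\varphi$ is locally the complex of vanishing cycles of $f|_{U^{\C^*}}$, up to a shift and a twist. The critical scheme of this function is $\Crit(f)^{\C^*}$, which is smooth. Hence the function is Morse-Bott, and its vanishing cycles form a shifted local system of rank one. As the components of $M^T$ are simply connected, $a^!b^*\varphi$ is a shifted constant sheaf on each of them. \epf

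\end{document}
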